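\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Singularities near the Mather--McGehee solutions]{Non-collision singularities near the Mather--McGehee solutions\\ and a conjecture of Anosov}
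\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mather and McGehee constructed solutions of the collinear four-body problem that become unbounded in finite time, after infinitely many regularized binary collisions. Anosov conjectured that there are collision-free singular solutions near them. We prove this for a nonempty open set of masses. By Theorem~\ref{thm:main}, every limit of collinear initial data leading to triple collision, in particular every datum of Mather and McGehee, is a limit of initial data of non-collision singularities of the planar problem. These solutions perform the same shuttling motion and stay in an arbitrarily thin strip around the line. The masses have to satisfy the conditions needed on the line and an open nondegeneracy condition on one three-body orbit. In Theorem~\ref{thm:masses} we verify all the conditions, without numerical computation, when $m_3<m_2\ll m_1$ and $m_4$ exceeds an explicit threshold.
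\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We fix four positive masses, identify the plane with $\C$, and consider Newton's equations
\begin{equation}\label{eq:newton}
\ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad i=1,\dots,4,
\end{equation}
with the center of mass at the origin. A \emph{non-collision singularity} is a solution on a bounded interval $[0,T)$ which has no collisions and is unbounded. We call a solution \emph{collinear} if the $q_i$ are real and $q_1\leq q_2\leq q_3\leq q_4$. Collinear solutions are continued through binary collisions by elastic bounces.

\medskip

Painlev\'e asked whether non-collision singularities exist. The first strong evidence came from Mather and McGehee \cite{MM}, who found collinear solutions that become unbounded in finite time. The first two bodies form a binary which moves to $-\infty$, the fourth body moves to $+\infty$, and the third goes back and forth between them. At each return the first three bodies pass very close to a triple collision, which ejects the third body at a much higher speed \cite{Mc}. These solutions have infinitely many binary collisions, so they do not answer Painlev\'e's question. Anosov \cite{A} conjectured that a true non-collision singularity can be found in a neighbourhood of them, once the bodies are allowed to leave the line; see the discussion in \cite[Section~1]{GHX}.

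Painlev\'e's question was later answered by other constructions: by Xia \cite{Xia} for five bodies in space, by Gerver \cite{G} for many bodies in the plane, and by Xue \cite{Xue} for four bodies in the plane. The work closest to ours is that of Gerver, Huang and Xue \cite{GHX}. They replace the collinear problem by an isosceles one, in which the binary travels and the triple collisions are equilateral. In that model they prove the analogue of Anosov's conjecture for a residual subset of an open set of masses, with a numerically verified transversality condition. The conjecture itself was left open.

\medskip

We prove the conjecture for an open set of masses. Anosov did not specify the meaning of ``neighbourhood'', and Theorem~\ref{thm:main} provides closeness in two senses. The initial datum is arbitrarily close to any given datum of Mather and McGehee, and the whole solution stays arbitrarily close to the line while performing the motion described above. The theorem applies to all masses for which the collinear mechanism works and which are nondegenerate in the sense of Definition~\ref{def:nondeg}. Theorem~\ref{thm:masses} shows that such masses exist. We do not prove that all masses for which the collinear mechanism works are nondegenerate.

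\medskip

As in \cite{MM}, we pass from a solution ending in triple collision to a nearby solution which makes one more round trip and then ends in triple collision. In the plane the third body has to be aimed. We cut the round trip into three pieces and glue them by a degree argument, so that no estimate on the derivative of the return map is needed. The phase of the binary is adjusted through its fast dependence on the energy, as in \cite{MM,Xue}.

The main difficulty lies in the binary collisions. A solution ending in a collinear triple collision is so nearly rectilinear that we cannot decide whether its many close approaches are collisions. We therefore allow them, and remove them at the next step. Each of them defines a hypersurface of initial data. The data of the next step spiral around the manifold of triple collision orbits, because Euler's configuration has complex exponents. (This spiralling was used by Moeckel \cite{Mo} and by Moeckel and Montgomery \cite{MoMo} to build symbolic dynamics for three bodies.) Hence they leave every hypersurface which is not tangent to the plane of the spiral. A symplectic argument shows what tangency would mean: the direction of the binary collision could be turned without destroying the triple collision that follows. We exclude this by analytic continuation in the turning angle.

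\section{Preliminary notions and results}\label{sec:prelim}

{\bf Notation.} We write $c_{12}$, $c_{34}$, $c_{123}$ for the centers of mass of the indicated bodies, and set
$$
\xi=q_2-q_1,\quad \eta=q_3-c_{12},\quad \zeta=q_4-c_{123},\quad V=\dot\zeta,\quad D=q_4-q_3,\quad Y=c_{34}-c_{12}.
$$
The first three bodies are described by $x=(\xi,\eta)\in\C^2$, with reduced masses $\mu_1,\mu_2$. Scalar products and gradients refer to the mass metric, so that the three-body problem reads $\ddot x=\nabla U(x)$. Its angular momentum is $J(x)=\langle ix,\dot x\rangle$. The energy and the angular momentum of all four bodies are $H$ and $\cJ$. We put $M=m_1+m_2$ and $a\wedge b=\Im(\bar ab)$.

A \emph{Jacobi field} is a solution of the linearized equations, and we identify it with its initial datum. The symplectic form $\Omega(v,v')=\langle v,\dot v'\rangle-\langle\dot v,v'\rangle$ is constant on pairs of Jacobi fields. The Hamiltonian vector field of a function $F$ is $X_F$. Along a collinear solution, the purely imaginary Jacobi fields are called \emph{transversal}.

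\subsection{Binary collisions}

A binary collision is \emph{simple} if the other two bodies do not collide at the same time, and \emph{simultaneous} otherwise. At the moment of collision, a pair is described by its energy and by the direction from which it arrives. We add these states to the phase space and use the following known facts; see \cite{LC} for simple collisions and \cite{SL,El,DD} for simultaneous ones.

\begin{proposition}[Regularization]\label{prop:reg}
The flow extends continuously through all binary collisions. Along a solution having only simple collisions, the flow between collision-free states is analytic and symplectic. The states just ejected from a simultaneous collision form an analytic submanifold, which in the collinear problem is a hypersurface.
\end{proposition}

From now on solutions are regularized in this way. Given a simple collision of a solution, let $F$ be the angular momentum of the pair at the corresponding pericenter, as a function of the nearby initial data. In the Levi-Civita variable $w$, whose square is the relative position, the pericenter is the transversal section $\Re(\bar ww')=0$, and $F$ is a multiple of $\Im(\bar ww')$, with $w'\neq0$. Thus $F$ is analytic, $dF\neq0$, and the collision persists exactly on $\{F=0\}$. Also, $F$ changes sign under complex conjugation.

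To \emph{twist} the collision by an angle $a$ is to rotate the direction of the colliding pair by $a$, keeping the time of collision and all other variables fixed.

\begin{lemma}\label{lem:char}
The integral curves of $X_F$ in $\{F=0\}$ are the curves obtained by twisting the collision.
\end{lemma}
\begin{proof}
The restriction of $\Omega$ to $\{F=0\}$ is the restriction of the extended form $dp\wedge dq-dH\wedge dt$ to the set of collision states. There $w=0$, so the term of the pair in $dp\wedge dq$ vanishes. The other terms do not involve the direction of the pair, which therefore spans the kernel.
\end{proof}

\subsection{Escaping solutions}

Let $h$ and $G$ be the Kepler energy and the angular momentum of $\xi$, per unit reduced mass. When the osculating orbit is a noncircular ellipse, possibly degenerate, let $g$ be the argument of its apocenter, $\ell$ the mean anomaly and $n(h)=(2|h|)^{3/2}/M$ the mean motion. We call $(h,g,G)$ the \emph{elements} of the binary.

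A solution of the three-body problem is \emph{escaping} if, as $t\to+\infty$, we have $\dot\eta\to ue^{i\alpha}$ with $u>0$ and the elements converge to those of a noncircular ellipse. The limits $(u,\alpha,h,g,G)$ are its \emph{asymptotic data}. Its energy is $\mu_1h+\mu_2u^2/2$.

\begin{lemma}\label{lem:escape}
Escaping is an open condition, and the asymptotic data are analytic functions of the initial state and of the masses, the case $m_2=m_3=0$ included. At late times they differ from $(|\dot\eta|,\arg\dot\eta,h,g,G)$ by $O(1/|\eta|)$, locally uniformly. The same bound holds for the derivatives of this difference with respect to $\dot\eta$, to the elements, and to relative variations of $\eta$.
\end{lemma}
\begin{proof}
The elements and the eccentric anomaly $E$ are analytic coordinates for the regularized Kepler problem. With $E$ as independent variable and $e$ the eccentricity, the equations for large $|\eta|$ are analytic and have the form
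\begin{equation}\label{eq:elements}
\frac{d(h,g,G)}{dE}=O(|\eta|^{-3}),\quad \frac{d\dot\eta}{dE}=O(|\eta|^{-2}),\quad
\frac{dt}{dE}=\frac{1-e\cos E}{n(h)}\bigl(1+O(|\eta|^{-3})\bigr),
\end{equation}
together with $d\eta/dE=\dot\eta\,dt/dE$. Start from a late state, with $\eta=\eta_0$ and $E=E_0$. Let $\eta/|\eta_0|$, $\dot\eta$, the elements and the masses vary in a small fixed complex polydisc, and keep $E$ real. A continuity argument shows that $\eta$ stays in a thin complex cone around its initial direction, with $|\eta|$ comparable to $|\eta_0|+E-E_0$. Hence $\dot\eta$ and the elements converge uniformly, and change by $O(1/|\eta_0|)$. The limits are holomorphic, and Cauchy's inequalities bound the derivatives.
\end{proof}

It follows that a transversal Jacobi field along a collinear escaping solution is determined by the variations of $\alpha,g,G$ and $J$. Indeed, $J=\mu_1\xi\wedge\dot\xi+\mu_2\eta\wedge\dot\eta$. If the four variations vanish, then at a late time the variations of $\arg\dot\eta$, $g$, $G$ and $\arg\eta$ are bounded by $O(1/|\eta|)$ times their own size, and so they vanish.

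\subsection{Euler's triple collision}\label{sec:euler}

Let $\cc$ be the collinear central configuration with $q_1<q_2<q_3$, normalized by $\nabla U(\cc)=-\frac29\cc$. On imaginary vectors, the Hessian of $U$ at $\cc$ has eigenvectors $i\cc$ and $i\ee$, with eigenvalues $-\frac29$ and $-\frac29(1+\nu)$; this defines $\nu$ and the real vector $\ee$. On $\cc$ and $\ee$ the eigenvalues are $\frac49$ and $\frac49(1+\nu)$. We shall assume $\nu>1/8$, and put $\omega=\frac16\sqrt{8\nu-1}$.

Near a collision of the first three bodies, \eqref{eq:newton} is the case $s=1$ of the system
\begin{equation}\label{eq:inner}
\ddot x=\nabla U(x)+s^2f_1(sx,\zeta),\qquad \dot\zeta=sV,\qquad \dot V=s^2f_2(sx,\zeta),
\end{equation}
where $f_1,f_2$ are analytic and $f_1(0,\zeta)=0$. The other values of $s\geq0$ will arise by scaling. Given $T$, set
$$
r=T-t,\qquad \tau=-\log r,\qquad \rho=r^{1/3},\qquad x=r^{2/3}X.
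$$
This version of McGehee's blow-up \cite{Mc} gives the autonomous analytic system
$$
X_{\tau\tau}-\tfrac13X_\tau-\tfrac29X=\nabla U(X)+O(\rho^6),\qquad \rho_\tau=-\tfrac13\rho,\qquad (\zeta,V)_\tau=O(\rho^3).
$$
It has the manifold of equilibria $X=e^{i\theta}\cc$, $\rho=0$, parametrized by $(\theta,\zeta,V)$. The nonzero eigenvalues are
$$
-\tfrac13,\ -\tfrac23,\ \kappa_-\qquad\text{and}\qquad \tfrac16\pm i\omega,\ \tfrac13,\ 1,\ \kappa_+,
$$
where $\kappa_-<-\frac23$ and $\kappa_+>1$ solve $\kappa^2-\frac13\kappa=\frac23+\frac49\nu$. The eigenvalues $\frac16\pm i\omega$ and $\frac13$ belong to transversal directions, and the others to collinear ones.

The stable and unstable manifolds of the equilibria depend analytically on the equilibrium and on $s$. Straightening them, we obtain a local analytic chart $(k,w,y)\in\R^5\times\R^3\times\R^5$ in which
\begin{equation}\label{eq:chart}
\begin{gathered}
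k_\tau=O(|w||y|),\\
w_\tau=\bigl(A_-+O(|w|+|y|)\bigr)w,\qquad y_\tau=\bigl(A_++O(|w|+|y|)\bigr)y.
\end{gathered}
\end{equation}
Here $A_-$ and $A_+$ carry the stable and the unstable eigenvalues, and $\rho$ is a component of $w$. We choose the chart compatible with rotations and conjugation, and identify the eigenplane of $\frac16\pm i\omega$ with $\C$.

A solution \emph{ends in an Euler collision} at time $T$ if it eventually lies in $\{y=0\}$. Let $Z$ be the set of initial data of such solutions of \eqref{eq:newton}. Near one of its points, by $Z$ we always mean the $8$-dimensional sheet parametrized by $T$, $\theta$, $\zeta(T)$, $V(T)$ and the two components of $w$ other than $\rho$. This sheet is analytic if all binary collisions of the solution are simple. On $Z$ we define the angle
$$
\delta=\arg\zeta(T)-\theta.
$$
For $s=0$ the solutions in $\{y=0\}$ are rotated collinear ones, since the stable directions are collinear.

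Finally, let $\cP$ be the unstable manifold of the equilibrium $X=\cc$ for the three-body problem. It is a $5$-dimensional manifold of zero energy solutions $p(t)$, with $|t|^{-2/3}p(t)\to\cc$ as $t\to-\infty$. By \eqref{eq:chart}, with $\tau=-\log|t|$,
\begin{equation}\label{eq:sigma}
y_p(\tau)=e^{(1/6+i\omega)\tau}\sigma(p)+o(e^{\tau/6})\qquad\text{as }\tau\to-\infty,
\end{equation}
where $\sigma:\cP\to\C$ is analytic. Up to scaling and time translation, $\cP$ contains two collinear solutions that are not homothetic. These \emph{branches} form the unstable manifold of the lower rest point on McGehee's collision manifold.

\section{The conditions on the masses and the main theorem}

The collinear mechanism needs the third body to be ejected, and to overtake the binary after bouncing off the fourth body.

\begin{definition}[Mather--McGehee masses]\label{def:MM}
We say that $m_1,\dots,m_4$ are Mather--McGehee masses if one of the two branches, denoted by $\gamma$, is escaping, and
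\begin{equation}\label{eq:return}
\frac{m_4-m_3}{m_4+m_3}>\frac{m_3}{m_1+m_2}.
\end{equation}
\end{definition}

We scale $\gamma$ so that $u=1$. Its binary then has asymptotic energy $h_*=-\mu_2/(2\mu_1)$. Up to a factor, there is a unique nonzero transversal Jacobi field $v_*$ along $\gamma$ which does not change $\alpha,g,G$, and it changes $J$. It describes a sideways shift of the escaping body. If $\nu>1/8$, then
\begin{equation}\label{eq:vstar}
v_*(t)=i\theta_*\gamma(t)+i|t|^{1/2}\Re\bigl(\sigma_*|t|^{-i\omega}\bigr)\ee+O(|t|^{1/3})\qquad\text{as }t\to-\infty,
\end{equation}
for some $\theta_*\in\R$ and $\sigma_*\in\C$.

\begin{definition}[Nondegenerate masses]\label{def:nondeg}
Mather--McGehee masses are nondegenerate if $\nu>1/8$, $\theta_*\neq0$ and $\sigma_*\neq0$.
\end{definition}

This is an open condition. Let $\cT$ be the set of collinear initial data whose solution, after finitely many binary collisions, ends in a collision of exactly the first three bodies. By the classical asymptotics of collisions \cite{Sp}, $\cT\subset Z$. The unbounded solutions of \cite{MM} are obtained as limits of points of $\cT$, by means of nested arcs of initial data which meet $\cT$; see also \cite{SX}.

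\begin{theorem}\label{thm:main}
Assume that the masses are nondegenerate Mather--McGehee masses. Let $\bar z$ belong to the closure of $\cT$ and let $\eps>0$. Then there is a solution of \eqref{eq:newton} on an interval $[0,T_\infty)$, $T_\infty<\infty$, with initial datum within $\eps$ of $\bar z$, such that:
\begin{itemize}
\item[(i)] it has no collisions;
\item[(ii)] $\Re q_1\to-\infty$, $q_2-q_1\to0$ and $\Re q_4\to+\infty$ as $t\to T_\infty$;
\item[(iii)] there are times $t_1<t_1'<t_2<t_2'<\cdots$ tending to $T_\infty$ with $(q_3-q_2)(t_k)\to0$ and $(q_4-q_3)(t_k')\to0$;
\item[(iv)] the quantity $\max_i|\Im q_i|+|\Im x|/|x|$ is less than $\eps$ on $[0,T_\infty)$ and tends to $0$ as $t\to T_\infty$.
\end{itemize}
\end{theorem}

The second term in (iv) says that the first three bodies stay almost on a horizontal line even at their own scale. The proof is completed in Section~\ref{sec:trip}. Until then the masses are as in the theorem. We begin with the three-body solutions that model the start and the end of a round trip.

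\begin{lemma}[Departure]\label{lem:exit}
There is a conjugation-invariant $4$-dimensional submanifold $P\subset\cP$ through $\gamma$ on which $(u,\alpha,g,G)$ are coordinates. Let $p_\delta\in P$ have coordinates $(1,\delta,\delta,0)$. There is $\delta_0>0$ such that, for $|\delta|<\delta_0$:
\begin{itemize}
\item[(a)] $|J(p_\delta)|$ and $|\sigma(p_\delta)|$ are comparable to $|\delta|$;
\item[(b)] if any binary collision of $p_\delta$ is twisted by a sufficiently small angle $a>0$, the resulting solution is escaping and has $(g-\alpha,G)\neq(0,0)$.
\end{itemize}
\end{lemma}
\begin{proof}
The transversal part of $T_\gamma\cP$ is the $3$-dimensional space of transversal fields that are $o(|t|^{2/3})$ at $-\infty$. It does not contain $v_*$, because $\theta_*\neq0$. So the differential of $(\alpha,g,G)$ is injective on it. Scaling changes $u$, and we take for $P$ an invariant slice transverse to time translation. The derivative of $p_\delta$ at $\delta=0$ is $i\gamma-v_*/\theta_*$. The rotation $i\gamma$ changes neither $J$ nor $\sigma$, while $v_*$ changes both. This proves (a).

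For (b) it suffices to show that the derivative of $(g-\alpha,G)$ with respect to $a$ is nonzero at $a=0$. At a late collision the twist adds $a$ to the osculating $g$ and changes nothing else. By Lemma~\ref{lem:escape} the derivative is then close to $(1,0)$, uniformly for small $\delta$. Finitely many collisions remain, and by continuity we may treat them at $\delta=0$. There the twist gives a nonzero transversal field which does not change $J$. If it changed neither $g-\alpha$ nor $G$, it would be a multiple of $i\gamma$. This is impossible, since it does not move the third body relative to the colliding pair.
\end{proof}

\begin{lemma}[Arrival]\label{lem:target}
For every $u_1\in(0,1)$ there is a collinear three-body solution which ends in triple collision at $t=0$ and is escaping in reversed time, with $(u,h)=(u_1,h_*)$. Near it, $(u,h)$ are topological coordinates on the surface of collinear solutions that end in triple collision at $t=0$.
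\end{lemma}
\begin{proof}
Reverse time. The collinear solutions ejected from triple collision at $t=0$ form an analytic surface homeomorphic to a plane, in which those of negative energy form a half-plane. Let $W$ be the open set of those which are escaping and have no collision between the second and third bodies. In the absence of such collisions $\eta$ is concave, so on $W$ it is concave and increasing. The function $\lambda=\mu_2u^2/(2\mu_1|h|)$ is analytic on $W$ and invariant under scaling.

By \cite{Mc}, one of the zero energy ejection solutions has collisions only between the first two bodies, its ratio $\xi/\eta$ stays below Euler's value, and $\frac{d}{dt}|x|^{3/2}\to\infty$ along it. If $\dot\eta$ tended to $0$, the bound $|\ddot\eta|\leq C/\eta^2$ would give $|x|=O(t^{2/3})$, a contradiction. So this solution lies in $W$, and $\lambda=1$ there.

Join it through negative energies to a homothetic solution of negative energy, which is not in $W$, and consider the first point of the path outside $W$. For this limit solution $\eta$ is still concave and nondecreasing. Hence it is global and the second and third bodies do not collide. Since it has negative energy and is not in $W$, we have $\dot\eta\to0$. On $W$ we have $u\leq\dot\eta(t)$ for all $t$, so $u$ and $\lambda$ tend to $0$ as the path approaches this point.

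Therefore $\lambda-u_1^2$ changes sign at some point of $W$. Being analytic, $\lambda$ is strictly monotone across the scaling orbits near that point. Scaling adjusts $h$, and the lemma follows.
\end{proof}

\section{Passing near a triple collision}\label{sec:passage}

Fix $z\in Z$, with solution $\bar q$ and collision time $T$. After a rotation, $\theta=0$. Fix a large $\tau_0$, so that $\bar q$ lies in the chart \eqref{eq:chart} from the time $t_0=T-e^{-\tau_0}$ on. In the next statement $p$ ranges in a compact subset of $\cP$, $t_*$ is a large constant, and all limits are uniform in $p$. We put $L=\frac32\log(1/s)$.

\begin{proposition}\label{prop:passage}
For small $s>0$ there are initial data $z_s(p)$ for \eqref{eq:newton}, continuous in $p$ and converging to $z$ as $s\to0$, whose solutions have the following properties.
\begin{itemize}
\item[(a)] On $[t_0,T-t_*s^{3/2}]$ the solution stays in the chart, within $o(1)$ of the union of the orbits of $\bar q$ and $p$. In particular it has no collisions there. Locally uniformly in $t$,
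$$
s^{-1}x(T+s^{3/2}t)\to p(t),\qquad (\zeta,V)(T+s^{3/2}t)\to(\bar\zeta,\bar V)(T),
$$
where the first limit holds for the regularized states.
\item[(b)] If the binary collisions of $\bar q$ are simple, there is a real linear map $\cL=\cL_z$ on $\C$ such that
$$
z_s(p)=z+s^{1/4}\bigl(\cL(e^{-i\omega L}\sigma(p))+o(1)\bigr).
$$
The $y$-component of the Jacobi field $\cL\sigma$ is asymptotic to $e^{(1/6+i\omega)\tau}\sigma$.
\item[(c)] Let $\Delta=q-\bar q$. For $t_0\leq t\leq T-s^{3/4}$,
$$
|\Delta x|+r|\Delta\dot x|\leq C\beta r^{1/2},\quad |\Delta\zeta|+|\Delta V|\leq C\beta,\qquad \beta=s^{1/4}\bigl(|\sigma(p)|+o(1)\bigr),
$$
with $C$ locally uniform in $z$.
\end{itemize}
If $z$ and $p$ are collinear, so is $z_s(p)$.
\end{proposition}
\begin{proof}
We solve a boundary value problem of Shilnikov type \cite{Sh,De} for \eqref{eq:chart} on $[\tau_0,L']$, where $L'=L-\log t_*$. At $\tau_0$ we prescribe the values of $(k,w)$ taken by $\bar q$, and at $L'$ we prescribe $y=y_p(L'-L)$. Consider the variation of constants formulas in the supremum norm with weights $1$, $e^{(\tau-\tau_0)/4}$ and $e^{(L'-\tau)/7}$ for $k$, $w$ and $y$. By the form of the nonlinear terms they define a contraction, uniformly in $L$, since the boundary values of $w$ and $y$ are small. The solution is continuous in $p$. It converges to $\bar q$ at bounded distance from $\tau_0$ and to $p$ at bounded distance from $L'$, and $k$ changes by $o(1)$. Let $z_s(p)$ be its state at time $0$. The function $s^{-1}x(T+s^{3/2}t)$ solves the three-body problem up to a term $O(s^3)$, and (a) follows.

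Now $y_\tau=(A_++B(\tau))y$, with $|B(\tau)|\leq C(e^{-(\tau-\tau_0)/4}+e^{-(L'-\tau)/7})$. The eigenvalues of $A_+$ with least real part are $\frac16\pm i\omega$. Gronwall's inequality, applied backwards, gives $|y|\leq Ce^{(\tau-L)/6}$. On $[\tau_0+j,L'-j]$ the integral of $|B|$ is small for large $j$. Hence, by \eqref{eq:sigma}, on this interval
$$
e^{(L-\tau)/6}y(\tau)=e^{i\omega(\tau-L)}\sigma(p)+o(1)
$$
as $s\to0$ and then $j\to\infty$. On $[\tau_0,\tau_0+j]$ the matrix $A_++B$ converges to the matrix of the variational equation for $y$ along $\bar q$. Since $e^{-L/6}=s^{1/4}$, we obtain (b), and also $|y|\leq C\beta e^{\tau/6}$ for $\tau\leq L/2$.

The differences of $(k,w)$ vanish at $\tau_0$. They solve a linear system with bounded propagator and forcing $O(|y|)$, so they obey the same bound. This is the estimate for $\Delta x$ in (c). The other one follows from $|\Delta\ddot\zeta|\leq C(|\Delta\zeta|+|\Delta x|)$.
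\end{proof}

For the rest of the section we assume that the binary collisions of $\bar q$ are simple. Let $\cN_z\subset T_zZ$ be the common kernel of the differentials of $T$, $\zeta(T)$, $V(T)$ and $H$.

\begin{lemma}\label{lem:orth}
The space $\cN_z$ has dimension $2$, and it is the $\Omega$-orthogonal of $T_zZ+\cL(\C)$.
\end{lemma}
\begin{proof}
We have $T_zZ=\ker dT\oplus\R X_H$. The $y$-component vanishes on $\ker dT$, and it grows like $e^\tau$ for $X_H$ and like $e^{\tau/6}$ on $\cL(\C)$. So $T_zZ+\cL(\C)$ has dimension $10$ in a phase space of dimension $12$. Since $\dim\cN_z\geq 8-6=2$, it is enough to prove orthogonality.

Let $v\in\cN_z$. Then $\Omega(v,X_H)=0$, because $dH(v)=0$. As $r\to0$, the components of $v$ satisfy $v_x=O(r^{2/3})$, $\dot v_x=O(r^{-1/3})$ and $v_\zeta,\dot v_\zeta\to0$. A field $v'\in\ker dT+\cL(\C)$ has $v'_x=O(r^{1/2})$, $\dot v'_x=O(r^{-1/2})$ and bounded $v'_\zeta,\dot v'_\zeta$. Thus the constant $\Omega(v,v')$ tends to $0$.
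\end{proof}

\begin{definition}[Rigid collisions]
A binary collision of $\bar q$, with defining function $F$, is rigid if $F=0$ and $X_F\in\cN$ on a whole neighbourhood of $z$ in $Z$.
\end{definition}

The spiral will remove the collisions that are not rigid. Near a collinear solution, the rigid ones are removed by the next term of the expansion.

\begin{lemma}\label{lem:second}
Let $z_0\in Z$ be collinear, with simple collisions, and let $F$ define a rigid one. If $z\in Z$ is close enough to $z_0$, $\delta=\delta(z)\neq0$ and $p_s\to p_\delta$, then $F(z_s(p_s))\neq0$ for small $s$.
\end{lemma}
\begin{proof}
Let $v=X_F(z)\in\cN_z$ and $\vartheta=d\theta(v)$. Since $F$ is odd under conjugation, $X_F(z_0)$ is transversal. The transversal coordinates on $Z$ are $\theta$, $\Im\zeta(T)$ and $\Im V(T)$, and the last two do not vary along $\cN$. Hence $\vartheta$ is bounded away from $0$ near $z_0$.

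Let $\tilde v$ be obtained from $v$ by subtracting $i\vartheta\bar x$ from $v_x$. Along $Z$, both $w$ and its variations are $O(e^{-\tau/4})$. Therefore $\tilde v_x=O(r^{11/12})$ and $\dot{\tilde v}_x=O(r^{-1/12})$. The equation for $\zeta$ gives $|v_\zeta|+|\dot v_\zeta|=O(r^{5/3})$. With $\Delta$ and $\beta$ as in Proposition~\ref{prop:passage}(c), put
$$
\Phi=\Omega(v,\Delta)+\vartheta\langle i\Delta x,\Delta\dot x\rangle=\Omega(\tilde v,\Delta)+\vartheta\bigl(J(x)-J(\bar x)\bigr).
$$
Taylor's formula gives $F(z_s(p_s))=\pm\Phi(t_0)+O(\beta^2)$.

Let $N=\nabla U(x)-\nabla U(\bar x)-\nabla^2U(\bar x)\Delta x$, so that $N=O(\beta^2r^{-5/3})$. The rotation invariance of $U$ gives
$$
\langle i\bar x,N\rangle+\langle i\Delta x,\nabla U(x)-\nabla U(\bar x)\rangle=0.
$$
The interaction with the fourth body is smooth, and contributes $O(\beta^2)$ to $\dot\Phi$. Hence
$$
\dot\Phi=\langle\tilde v_x,N\rangle+O(\beta^2)=O(\beta^2r^{-3/4}),
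$$
and $\Phi$ changes by $O(\beta^2)$ between $t_0$ and $T-s^{3/4}$.

At $r=s^{3/4}$ we have $\Omega(\tilde v,\Delta)=O(\beta r^{5/12})=o(\sqrt s)$. Moreover $\dot J=O(|x|^2)=O(r^{4/3})$ in the chart. Comparing with the times $T$ and $T-t_*s^{3/2}$, we find $J(\bar x)=o(\sqrt s)$ and $J(x)=\sqrt s\,(J(p_\delta)+o(1))$. Altogether,
$$
F(z_s(p_s))=\sqrt s\,\bigl(\pm\vartheta J(p_\delta)+O(|\sigma(p_\delta)|^2)+o(1)\bigr).
$$
Since $\delta(z)\to0$ as $z\to z_0$, Lemma~\ref{lem:exit}(a) concludes the proof.
\end{proof}

We call $z\in Z$ \emph{good} if its binary collisions are simple, $\cJ(z)\neq0$, $0<|\delta(z)|<\delta_0$, and the following holds. Whenever $s_N=\mathrm{const}/N$ and $p_N\to p_\delta$, for infinitely many $N$ the solution starting at $z_{s_N}(p_N)$ has no collision before the time $T-t_*s_N^{3/2}$.

\begin{corollary}\label{cor:good}
Let $z_0\in Z$ have only simple collisions and $|\delta(z_0)|<\delta_0$. If $z_0$ is collinear, or has no rigid collision, then it is a limit of good points.
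\end{corollary}
\begin{proof}
Let $F$ define a collision which is not rigid. By analyticity there are two cases. In the first, $F\neq0$ on an open dense subset of $Z$ near $z_0$. In the second, $F$ vanishes on $Z$ and $X_F\notin\cN$ on such a subset; there $dF\circ\cL\neq0$ by Lemma~\ref{lem:orth}. Choose $z$ in all these finitely many subsets, with $\cJ\neq0$ and $\delta\neq0$. Then $\sigma(p_\delta)\neq0$.

For $s=s_N$, the numbers $e^{-i\omega L}$ accumulate at every point of the unit circle. Take a subsequence along which the limit of $e^{-i\omega L}\sigma(p_N)$ avoids the kernels of the nonzero forms $dF\circ\cL$. By Proposition~\ref{prop:passage}(b), all collisions that are not rigid disappear for large $N$ in this subsequence. The rigid ones disappear by Lemma~\ref{lem:second}.
\end{proof}

\section{From one triple collision to the next}\label{sec:trip}

During a round trip we replace $q(t)$ by $q(T+\sqrt s\,t)$. This solves the four-body problem with gravitational constant $s$, and its angular momentum is $\sqrt s\,\cJ$. In these units the \emph{inner variables} $s^{-1}x(t'+st)$, around any time $t'$, solve \eqref{eq:inner}. The elements of the binary will always be those of the inner variable $\xi/s$.

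\subsection{Free flight}

As $s\to0$, the three points $c_{12},q_3,q_4$ move uniformly between encounters.

\begin{lemma}\label{lem:flight}
Consider solutions with gravitational constants $s\to0$, and times $t_s\to t'$. Assume one of the following.
\begin{itemize}
\item[(a)] The inner variables around $t_s$ converge to an escaping solution, and $(\zeta,V)(t_s)$ converges to a limit with $\zeta\neq0$.
\item[(b)] The functions $s^{-1}D(t_s+st)$ converge to a hyperbolic Kepler motion, possibly with collision. Moreover $(Y,\dot Y)(t_s)$ converges to a limit with $Y\neq0$, and the elements at $t_s$ converge to those of a noncircular ellipse.
\end{itemize}
Let the three points move uniformly from their limit positions at $t'$, with the resulting asymptotic velocities, and suppose that they are distinct on $(t',t'']$. Then the true positions converge to these uniformly. On $[t_s+Ks,t'']$ the velocities and the elements converge uniformly to their asymptotic values, as $s\to0$ and then $K\to\infty$. On that interval the mutual distances of the three points are at least $c(t-t_s)$, and
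$$
s\bigl(\ell(t'')-\ell(t_s+Ks)\bigr)\to n(h)(t''-t').
$$
The same holds in reversed time. It also holds if one collision of the binary is twisted at a time when $|\eta|/s\to\infty$, except that $g$ then jumps by the twisting angle.
\end{lemma}
\begin{proof}
For large $K$ and small $s$, the velocities and the elements at $t_s+Ks$ are close to their asymptotic values. As long as they remain close, the distances are at least $c(t-t_s)$ and $|\xi|\leq Cs$. The accelerations of the three points are then $O(s/(t-t_s)^2)$, so the velocities change by $O(1/K)$. The first and third equations in \eqref{eq:elements} hold in the inner variables, with errors $O(s^3/(t-t_s)^3)$. So the elements change by $O(1/K^2)$, which closes the continuity argument. The third equation gives the limit of $s\ell$, because $\ell-E$ is bounded. None of these bounds depends on $g$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:step}
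Let $z\in Z$ with $|\delta|<\delta_0$. There are $s_N=\mathrm{const}/N$ and $p_N\to p_\delta$ such that $z_N=z_{s_N}(p_N)$ belongs to $Z$ for large $N$. The new collision time is greater than $T$ and tends to $T$. Moreover $\delta(z_N)\to0$, and the value of $\zeta$ at the new collision tends to $\Lambda\zeta(T)$, where $\Lambda>1$ depends only on the masses. If $z$ is collinear, then $z_N$ can be taken collinear.
\end{proposition}
\begin{proof}
\emph{The limit motion.} Rotate so that $\zeta(T)=R>0$. Then $p_\delta$ has $\alpha=g=G=0$. At time $0$ of the new units, $c_{12}=q_3$ and the fourth body is at rest. The third body leaves with velocity $v=M/(M+m_3)$, and the binary with velocity $-vm_3/M$. At time $t_R^*=R/v$ the third body bounces elastically off the fourth. It then approaches the binary with relative speed
$$
u_1=v\Bigl(\frac{m_4-m_3}{m_4+m_3}-\frac{m_3}{M}\Bigr),
$$
which lies in $(0,1)$ by \eqref{eq:return}, and reaches it at a time $t_C^*$. The binary has moved to the left and the fourth body to the right, so $\zeta=\Lambda R$ with $\Lambda>1$ at that time. Fix $0<t_1<t_R^*<t_2<t_C^*$, and put
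$$
s=s_N=\frac{n(h_*)\,t_C^*}{2\pi N}.
$$

\emph{Three families of solutions.} In each family the parameters range over a small closed ball around the values given by the limit motion, which we call \emph{central}.

Family A has $4$ parameters. It consists of the solutions starting at $z_s(p)$, with $p\in P$, followed until $t_1$.

Family B has the $12$ parameters $(t_R,Y,\dot Y,\dot D_-,\psi,h,g,G,\lambda)$. At time $t_R$, put $D/s$ at the pericenter of the Kepler hyperbola with incoming velocity $\dot D_-$ and outgoing velocity $|\dot D_-|e^{i\psi}$. These velocities are nearly opposite, and the regularized state depends continuously on them. Give $(Y,\dot Y)$ and the elements the listed values, and set $\ell=\lambda/s$. Follow this solution on $[t_1,t_2]$. The central value of $\lambda$ is $n(h_*)t_R^*$.

Family C has the $8$ parameters $(t_C,\zeta,V,\theta,u,h)$. It consists of the solutions which end in an Euler collision at time $t_C$, with limits $(\theta,\zeta,V)$, followed back to $t_2$. In the chart for the inner variables, they have the same stable coordinates $w$ as the solution of Lemma~\ref{lem:target} with data $(u,h)$ near $(u_1,h_*)$.

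We regard $\ell$ as a real number, continuous in time and in the parameters. In family A we choose it bounded at time $Ks$. In family C we choose it equal to $2\pi N$ plus a bounded quantity at time $t_C-Ks$.

\emph{Matching.} The twelve numbers $(Y,\dot Y,D,\dot D,h,g,G,s\ell)$ determine the state. Let $\Psi_N\in\R^{24}$ collect their differences between A and B at $t_1$, and between B and C at $t_2$. This is a continuous function of the $24$ parameters. By Proposition~\ref{prop:passage}(a) and Lemma~\ref{lem:flight}, it converges uniformly to a smooth map $\Psi$, computed from uniform motions. The map $\Psi$ vanishes at the central values.

We solve $\Psi=0$. The line $D(t)$ coming from A must pass through $0$, so $\alpha=0$. This determines all parameters of B except $\psi$ in terms of $u,g,G$. After $t_R$, the vector $\eta=Y-m_4D/(m_3+m_4)$ must vanish at $t_C$, so $\psi=0$. The parameters of C are now determined, and $\theta=0$. In family C the limit binary has $g=\theta$ and $G=0$, hence $g=G=0$ throughout. Only the parameter $u$ of A remains, together with the equation $n(h)t_C=n(h_*)t_C^*$. Since $h=u^2h_*$ and $t_C=t_C^*/u$, this equation reads $u^2=1$.

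The same elimination applies to the linearized equations, so $d\Psi$ is invertible at the central values. By Brouwer degree, $\Psi_N$ has zeros which converge to them. At a zero the three pieces form one solution, which has the stated properties. If $z$ is collinear, we restrict the argument to collinear parameters and states.
\end{proof}

\subsection{The new binary collisions}

In this subsection $z$ is good, and $z_N$ is given by Proposition~\ref{prop:step}. The collisions of $z_N$ which occur after its solution has entered the chart around the triple collision of $z$ are called \emph{new}.

\begin{lemma}\label{lem:34}
For large $N$, no new collision is between the third and the fourth body. In particular all collisions of $z_N$ are simple.
\end{lemma}
\begin{proof}
Such a collision could only occur at $t_R$; suppose that it does. We compare the rotations of $D$ and $Y$ on $I=[Ks,t_C-Ks]$. Put $d(t)=\min(t,t_C-t)$. By Lemma~\ref{lem:flight}, on $I$ the binary is at distance at least $c\,d(t)$ from the other bodies, $|Y|\geq c$ and $|\xi\wedge\dot\xi|\leq Cs$. Also $|D|$ is comparable to $|t-t_R|$ when $|t-t_R|\geq\sqrt s$.

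Write $\ddot D=-msD/|D|^3+f$, with $m=m_3+m_4$. Then $|f|\leq Cs/d^2$ on $I$, and $|f|\leq Cs|D|$ near $t_R$. The quantity $k=D\wedge\dot D$ vanishes at $t_R$. Hence $|k|\leq Cs/d$ on $I$, and $|k|\leq Cs(|t-t_R|+s)^3$ near $t_R$. The Runge--Lenz vector satisfies
$$
\frac{d}{dt}\Bigl(\frac{D}{|D|}+\frac{ik\dot D}{ms}\Bigr)=\frac{i(\dot k\dot D+kf)}{ms}.
$$
It follows that the directions of $D$ at the times $t_R\pm\sqrt s$ differ by $O(s)$. On the rest of $I$ the angular velocity of $D$ is $k/|D|^2=O(s/d)$. So the directions of $D$ at the two ends of $I$ differ by $O(s\log(1/s))$.

On the other hand, conservation of angular momentum shows that $Y\wedge\dot Y$ is a fixed positive multiple of $\sqrt s\,\cJ(z_N)$, up to $O(s/d)$. Since $\cJ(z_N)\to\cJ(z)\neq0$, the vector $Y$ turns on $I$ by an angle comparable to $\sqrt s$. But at both ends of $I$ we have $\eta=O(s)$, so the directions of $Y$ and $D$ agree there up to $O(s)$. This is a contradiction.
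\end{proof}

\begin{proposition}\label{prop:norigid}
For large $N$, no new collision of $z_N$ is rigid.
\end{proposition}
\begin{proof}
Suppose that, for infinitely many $N$, there is a new rigid collision at a time $t_N$. Along a subsequence we are in one of three cases.
\begin{itemize}
\item[(1)] $t_N/s$ converges, and the collision converges to one of $p_\delta$.
\item[(2)] $t_N/s\to\infty$ and $(t_C-t_N)/s\to\infty$. By Lemma~\ref{lem:34}, the collision is between the first two bodies.
\item[(3)] $(t_C-t_N)/s$ converges, and the collision converges to one of the solution in Lemma~\ref{lem:target}.
\end{itemize}
Let $q^a$ be the curve which follows the solution of $z_N$ until $t_N$, and the solution twisted by $a$ afterwards. Twisting does not change the angular momentum. Fix a small $a_0>0$. In case (1) we require that Lemma~\ref{lem:exit}(b) apply on $(0,a_0]$, with asymptotic data close to those of $p_\delta$.

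Fix also a small $\kappa>0$. Call $a$ \emph{admissible} if $q^a$ passes through a pericenter of $D$ as in family B and then ends as in family C, with all parameters except the $g$ and $\lambda$ of family B at distance at most $\kappa$ from the central values. By compactness of these parameter sets, with $g$ and $\ell$ taken modulo $2\pi$, admissibility is a closed condition, and the parameters of $q^a$ are continuous in $a$. Rigidity means in particular that $X_F$ is tangent to $Z$ near $z_N$. So small angles are admissible, by Lemma~\ref{lem:char}. Let $[0,a_N]$ be the maximal interval of admissible angles in $[0,a_0]$.

We claim that either $a_N=a_0$, or some parameter of $q^{a_N}$ is at distance exactly $\kappa$ from its central value. The proof of Lemma~\ref{lem:34} used only the angular momentum and the bounds of Lemma~\ref{lem:flight}, so it applies to $q^{a_N}$. Thus all its collisions are simple, and the state of $q^a$ shortly before the final collision is analytic in $a$ near $a_N$. For $a\leq a_N$ this state lies in the analytic sheet of Euler collision orbits. Hence it does so for all $a$ near $a_N$. If the claim were false, the interval would not be maximal.

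Pass to a subsequence along which $a_N\to a$ and the parameters of $q^{a_N}$ converge. In cases (1) and (2), Lemma~\ref{lem:flight} shows that the limits satisfy the matching equations for positions, velocities and elements. As in the proof of Proposition~\ref{prop:step}, these force the three points to move on the real axis, and the binary to arrive with $g=G=0$.

In case (1), the solution obtained from $p_\delta$ by twisting by $a$ therefore has $g-\alpha=G=0$, and Lemma~\ref{lem:exit}(b) gives $a=0$. In case (2) the binary arrives with $g=a$, so again $a=0$. In case (3) the inner variables after the twist converge to a solution in $\{y=0\}$ with $s=0$. Such a solution moves on a fixed line, while the twisted pair makes the angle $a$ with the line to the remaining body. So $a=0$ in this case too.

Since $a=0$, the limit motion is that of $z_N$, and the limit parameters are central. This contradicts both alternatives of the claim.
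\end{proof}

\subsection{Proof of the main theorem}

We first remove the simultaneous collisions from the starting solution.

\begin{lemma}\label{lem:simple}
The points of $\cT$ having only simple binary collisions are dense in $\cT$.
\end{lemma}
\begin{proof}
We work in the collinear phase space. Near $z\in\cT$, the sheet of $Z$ is a topological hypersurface. By Proposition~\ref{prop:reg}, so is the set $S$ on which a given simultaneous collision of $z$ persists. After moving $z$ slightly in its sheet, each of these finitely many sets either misses $z$ or contains the sheet near $z$. In the second case $S$ coincides with the sheet near $z$, by invariance of domain. The collinear points $z_N$ of Proposition~\ref{prop:step} are not in this sheet. So for large $N$ their only possible simultaneous collision is the one at $t_R$.

It remains to show that this collision does not stay simultaneous on a whole neighbourhood of $z_N$ in its own sheet. Suppose that it does. In family C, replace $\zeta$ by $\zeta+a$, where $0\leq a\leq a_0$ and $a_0$ is small and independent of $N$. Follow the solution backwards to the first collision of the third and fourth bodies. By Lemma~\ref{lem:flight}, this happens at a time $t_R(a)+o(1)$, where $t_R(a)$ is a nonconstant affine function.

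For $a$ near $0$ this collision is simultaneous with the $j$-th collision of the binary, counted backwards, for some fixed $j$. The set of such $a$ is closed. By the analyticity statements in Proposition~\ref{prop:reg}, an interval contained in this set extends beyond its endpoint. So the set is all of $[0,a_0]$. But Lemma~\ref{lem:flight} gives $2\pi sj=n(h_*)(t_C^*-t_R(a))+o(1)$, which for large $N$ cannot hold at both $a=0$ and $a=a_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:simple} we may assume that $\bar z\in\cT$ has only simple collisions. Let $\eps_k=2^{-k}\eps_0$, with $\eps_0$ small compared with $\eps$. For a unit complex number $e$, put
$$
\varphi_e=\max_i|\Im(\bar eq_i)|+|\Im(\bar ex)|/|x|.
$$
By \eqref{eq:chart} and Lemma~\ref{lem:escape}, the supremum over $t$ of $|\Im(e^{-i\delta}p_\delta)|/|p_\delta|$ tends to $0$ with $\delta$. Choose $\delta_k'\in(0,\delta_0)$ so that it is less than $\eps_k/2$ for $|\delta|<\delta_k'$.

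We construct good points $z^k$ with $|\delta(z^k)|<\delta_k'$. We write $T_k$ for their collision times and $R_ke_k$, with $|e_k|=1$, for the values of $\zeta$ at collision. We also construct times $T_k^-<T_k$ and nested closed balls $B_k$ centered at $z^k$. Consider the inequalities
\begin{equation}\label{eq:induction}
\varphi_{e_k}<\eps_k,\quad |\xi|<\eps_k,\quad \Re(\bar e_kc_{12})<-cR_k,\quad \Re(\bar e_kq_4)>cR_k,\quad |q|<CR_k,
\end{equation}
where $c,C>0$ depend only on the masses.

By Corollary~\ref{cor:good} we can choose a good point $z^0$ so close to $\bar z$ that $|z^0-\bar z|<\eps_0$, $|e_0-1|<\eps_0$ and $\varphi_1<\eps_0$ on $[0,T_0)$. Given $z^k$, choose $T_k^-$ so close to $T_k$ that \eqref{eq:induction} and $|x|<\eps_k$ hold on $[T_k^-,T_k)$. Choose $B_k$ inside the interior of $B_{k-1}$, of radius less than $\eps_k$, so small that the open conditions obtained so far on $[0,T_k^-]$ hold on all of $B_k$.

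Apply Proposition~\ref{prop:step} to $z^k$. Since $z^k$ is good, for infinitely many $N$ all collisions of $z_N$ are new, and in particular none occurs on $[0,T_k^-]$. By Lemma~\ref{lem:34} and Proposition~\ref{prop:norigid} they are simple and not rigid. So Corollary~\ref{cor:good} gives a good point $z^{k+1}$ arbitrarily close to $z_N$ in its sheet. If $N$ is large and $z^{k+1}$ is close enough to $z_N$, then $z^{k+1}$ lies in the interior of $B_k$, $|\delta(z^{k+1})|<\delta_{k+1}'$, and
$$
0<T_{k+1}-T_k<\eps_k,\qquad R_{k+1}>\tfrac12(1+\Lambda)R_k,\qquad (1+R_k)|e_{k+1}-e_k|<\eps_k.
$$
Moreover, by Proposition~\ref{prop:passage}(a) and Lemma~\ref{lem:flight}, the solution of $z^{k+1}$ satisfies three further conditions. It has no collision on $[0,T_k^-]$, it satisfies \eqref{eq:induction} on $[T_k^-,T_{k+1})$, and $|D|<\eps_k$ at some time of that interval. We take $T_{k+1}^-$ later than this time. These are the open conditions imposed on $B_{k+1}$.

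The balls $B_k$ shrink to a point. Its solution has no collision on $[0,T_\infty)$, where $T_\infty=\lim T_k<\infty$, and it satisfies \eqref{eq:induction} on each $[T_k^-,T_{k+1}^-]$. The directions $e_k$ converge to some $e$, with $(1+R_k)|e-e_k|\leq2\eps_k$. So $\varphi_e\leq C'\eps_k$ on $[T_k^-,T_{k+1}^-]$, and $\varphi_e\leq C'\eps_0$ before. Since $R_k\to\infty$, the solution $\bar eq(t)$ has all the required properties if $\eps_0$ is small enough.
\end{proof}

\section{The case of two light bodies}\label{sec:masses}

We finally show that the hypotheses of Theorem~\ref{thm:main} can be met.

\begin{theorem}\label{thm:masses}
Let $a>b>0$ with $a+b=1$, and let $m_1=1$, $m_2=am$, $m_3=bm$. If $m>0$ is small enough and
$$
m_4>m_3\,\frac{m_1+m_2+m_3}{m_1+m_2-m_3},
$$
then these are nondegenerate Mather--McGehee masses.
\end{theorem}

\begin{proof}
The condition on $m_4$ is \eqref{eq:return}. For a collinear three-body solution put $r_j=q_j-q_1$, $d=r_3-r_2$, $r=ar_2+br_3$ and $\chi=d/r$. Then
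\begin{equation}\label{eq:dr}
\ddot d=r_2^{-2}-r_3^{-2}-md^{-2},\qquad \ddot r=-(1+m)(ar_2^{-2}+br_3^{-2}).
\end{equation}
The corresponding components $y_2,y_3,y_d,y$ of a transversal field satisfy
\begin{equation}\label{eq:yy}
\ddot y_d=\frac{y_2}{r_2^3}-\frac{y_3}{r_3^3}-\frac{my_d}{d^3},\qquad \ddot y=-(1+m)\Bigl(\frac{ay_2}{r_2^3}+\frac{by_3}{r_3^3}\Bigr).
\end{equation}
Euler's ratio $\chi_m$ satisfies $\chi_m^3\sim m/3$ as $m\to0$. By \eqref{eq:yy}, $1+\nu\to4$, so $\nu>1/8$. For the other conditions it suffices to argue along subsequences of an arbitrary sequence $m\to0$.

\emph{Step 1: the branch.} Let $\gamma$ be the branch on which $\chi$ increases from $\chi_m$. Divide the Lagrangian by $m$, and use polar coordinates $(\varrho,\phi)$ for the mass metric. Let $U_m(\phi)$ be the potential on the unit circle, and put $\mathsf v=\varrho^{1/2}\dot\varrho$, $\mathsf w=\varrho^{3/2}\dot\phi$. At zero energy,
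$$
\mathsf v^2+\mathsf w^2=2U_m(\phi),\qquad d\mathsf v/d\phi=\mathsf w/2,
$$
and $\mathsf v$ starts from $-(2\min U_m)^{1/2}$. Hence $\mathsf w>0$ and $\mathsf v<0$ until $\chi$ reaches a small fixed value $\chi_0$. On $[\chi_m,\chi_0]$ we have $U_m-U_0\to0$ uniformly, because $m/\chi_m\to0$.

So, after scaling, the state at $\chi=\chi_0$ converges to a zero energy state of two uncoupled Kepler problems. The functions $\mathsf v(\phi)$ converge as well. In the past of the limit solution, $\chi$ therefore stays in $(0,\chi_0]$ and both $r_2$ and $r_3$ are unbounded. The two Kepler energies are then nonnegative, hence both zero. We can normalize $\gamma$ so that the limit is
$$
r_2=(9/2)^{1/3}|t|^{2/3},\qquad r_3=(9/2)^{1/3}|t-2|^{2/3}.
$$
The convergence continues through the regularized collision at $t=0$, until the light bodies meet at $t=1$ with velocities $v$ and $-v$. Here $v>0$ is the parabolic speed. By \eqref{eq:dr}, in the limit $\dot r$ is continuous at $t=1$ and $\dot d$ changes sign. The new velocities are
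$$
\dot r_2=(4a-3)v,\qquad \dot r_3=(4a-1)v.
$$
Since $\frac12<a<1$, the second body is now elliptic and the third is hyperbolic. They do not meet again, because at any given radius the third is faster. By Lemma~\ref{lem:escape}, $\gamma$ is escaping for small $m$.

\emph{Step 2: the limit of $v_*$.} Normalize $v_*$ so that its Cauchy data at two fixed times, slightly before and after $t=1$, have total norm $1$. On each side of $t=1$ it converges to a Jacobi field of the Kepler problems.

Put $\kappa=d\dot y_d-\dot dy_d$. Near $t=1$ we have $|\dot\kappa|\leq C(|y|+|y_d|)$, $\frac{d}{dt}(y_d/d)=\kappa/d^2$ and $|\dot d|\geq c$. Integrating towards the collision from either side gives $|y_d|\leq C(1+\sup|\kappa|)$. By Gronwall's inequality, $y_d$, $y$ and $\kappa$ are uniformly bounded. So in the limit $y$, $\dot y$ and $\kappa$ are continuous at $t=1$. The linearized Runge--Lenz vector $my_d/d+\kappa\dot d$ is continuous through the collision, and its derivative is $\dot\kappa\dot d+\kappa(r_2^{-2}-r_3^{-2})$. Hence in the limit $\kappa\dot d$ is continuous too. Since $\dot d$ changes sign, $\kappa(1)=0$. This means that $y_d=0$ on both sides of $t=1$.

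For each Kepler problem, the quantities
\begin{equation}\label{eq:kepler}
k_j=r_j\dot y_j-\dot r_jy_j\qquad\text{and}\qquad y_j/r_j+k_j\dot r_j
\end{equation}
are constant, also through collisions with the first body. By Lemma~\ref{lem:escape}, the limit field does not change $\alpha,g,G$. So for $t>1$ we have $y_2=0$, and $y_3/r_3\to0$ at infinity. Then $y_3(1)=0$, and \eqref{eq:kepler} gives $k_3=0$, because $\dot r_3$ is strictly decreasing. Thus the limit vanishes for $t>1$.

For $t<1$ it is therefore nonzero, with $y_2(1)=y_3(1)=0$, $ak_2+bk_3=0$ and $k_2\neq0$. In particular it has zero angular momentum and is not a rotation. By \eqref{eq:kepler},
\begin{equation}\label{eq:tilt}
\lim_{t\to-\infty}y/r=ak_2v-bk_3v=2ak_2v\neq0.
\end{equation}

\emph{Step 3: uniform estimates in the past.} We return to $m>0$, on the part of $\gamma$ where $\chi\leq\chi_0$. We use the variable $\tau=\frac32\log r$, which increases towards the past. The symbol $o$ denotes quantities that are uniformly small when $\chi_0$ and $m$ are small. Since $\mathsf w=o$, we have $r\dot r^2=2+o$, and $\lambda=-\dot\tau$ satisfies
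$$
\lambda^2=(\tfrac92+o)r^{-3},\qquad (\log\lambda)_\tau=-1+o.
$$
By \eqref{eq:dr}, the function $p=(\log d)_\tau$ satisfies $p_\tau\leq(1+o)p-p^2+\frac49+o$. The right side is negative for $p\leq-\frac12$, while $p\to\frac23$ as $\tau\to\infty$. Hence $p>-\frac12$, and
$$
0\leq S:=-2(\log\chi)_\tau\leq\tfrac73.
$$

Put $K=r\dot y-\dot ry$ and $\beta=y_d/d-y/r$. The quantity $j=K/(1+m)+ab\kappa$ is constant, and $j\to0$ by Step 2. From \eqref{eq:dr} and \eqref{eq:yy},
$$
\dot\beta=\frac{\kappa}{d^2}-\frac{K}{r^2},\qquad \dot\kappa=-W\beta,\qquad W=rd\,(r_2^{-3}-r_3^{-3}).
$$
Here $W$ equals $3\chi^2/r$ times a smooth function of $\chi$ with value $1$ at $0$. Eliminating $\beta$ and $K$, we obtain
$$
\kappa_{\tau\tau}+\bigl(S-\tfrac13+o\bigr)\kappa_\tau+\bigl(\tfrac23+o\bigr)\kappa=\bigl(\tfrac23+o\bigr)\chi^2j.
$$
Consider the quadratic forms
$$
E=\kappa_\tau^2-\tfrac13\kappa\kappa_\tau+\tfrac23\kappa^2,\qquad Q=\kappa_\tau\bigl(2\kappa_\tau-\tfrac13\kappa\bigr).
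$$
The form $E$ is positive definite, and the extreme values of $Q/E$ are $1\pm\sqrt{24/23}$. So $-\frac1{40}E\leq Q\leq(2+\frac1{40})E$. A direct computation gives
$$
E_\tau=\bigl(\tfrac13+o\bigr)E-SQ+O\bigl(\chi^2|j|\sqrt E\bigr).
$$
With $\tilde E=E/\chi^4$, it follows that
\begin{equation}\label{eq:energy}
E_\tau\leq\tfrac25E+C|j|\sqrt E,\qquad \tilde E_\tau\geq\tfrac14\tilde E-C|j|\sqrt{\tilde E}.
\end{equation}

The first inequality gives $|\kappa|+|K|\leq Ce^{\tau/5}$, uniformly in $m$. Therefore
$$
|(y/r)_\tau|=\frac{|K|}{\lambda r^2}\leq Ce^{\tau/5-\tau/3},
$$
which is uniformly integrable. So $\theta_*=\lim_{t\to-\infty}y/r$ converges to the number in \eqref{eq:tilt}, and $\theta_*\neq0$ for small $m$.

The limit field is not a rotation and has $j=0$, so $(\kappa,\beta)\neq(0,0)$ for it. Hence $\tilde E$ is bounded away from $0$ at $\chi=\chi_0$. Since $j\to0$, the second inequality in \eqref{eq:energy} shows that $\tilde E\to\infty$ as $\tau\to\infty$, for small $m$. As $\chi\to\chi_m>0$, also $E\to\infty$. But if $\sigma_*$ vanished, then \eqref{eq:vstar} and its time derivative would show that $\kappa$ and $\kappa_\tau$ are bounded. Thus $\sigma_*\neq0$.
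\end{proof}

\begin{remark}[Other masses]
The triples $(m_1,m_2,m_3)$ for which $\nu>1/8$ and a given branch is escaping form an open set. On it, with the normalization $dJ(v_*)=1$, the numbers $\theta_*$ and $\sigma_*$ are locally analytic functions, by Lemma~\ref{lem:escape} and the analytic dependence of unstable manifolds on parameters. Consider any connected component which contains triples from Theorem~\ref{thm:masses}. Outside a proper analytic subset of it, Theorem~\ref{thm:main} applies for every $m_4$ satisfying \eqref{eq:return}. We do not know whether $\theta_*$ or $\sigma_*$ can vanish identically on another component, and we have not treated the case $\nu\leq1/8$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{A} D.~V. Anosov, \emph{Smooth dynamical systems. Introductory article}, Amer. Math. Soc. Transl. 125 (1985), 1--20.

\bibitem{De} B.~Deng, \emph{The \v{S}il'nikov problem, exponential expansion, strong $\lambda$-lemma, $C^1$-linearization, and homoclinic bifurcation}, J. Differential Equations 79 (1989), 189--231.

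\bibitem{DD} N.~Duignan and H.~R. Dullin, \emph{On the $C^{8/3}$-regularisation of simultaneous binary collisions in the planar 4-body problem}, arXiv:2103.13004.

\bibitem{El} M.~S. ElBialy, \emph{Collision-ejection manifold and collective analytic continuation of simultaneous binary collisions in the planar $N$-body problem}, J. Math. Anal. Appl. 203 (1996), 55--77.

\bibitem{G} J.~L. Gerver, \emph{The existence of pseudocollisions in the plane}, J. Differential Equations 89 (1991), 1--68.

\bibitem{GHX} J.~Gerver, G.~Huang and J.~Xue, \emph{A new mechanism for noncollision singularities}, arXiv:2202.08534.

\bibitem{LC} T.~Levi-Civita, \emph{Sur la r\'egularisation du probl\`eme des trois corps}, Acta Math. 42 (1920), 99--144.

\bibitem{MM} J.~N. Mather and R.~McGehee, \emph{Solutions of the collinear four body problem which become unbounded in finite time}, in Dynamical Systems, Theory and Applications, Lecture Notes in Phys. 38, Springer, 1975, 573--597.

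\bibitem{Mc} R.~McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math. 27 (1974), 191--227.

\bibitem{Mo} R.~Moeckel, \emph{Chaotic dynamics near triple collision}, Arch. Rational Mech. Anal. 107 (1989), 37--69.

\bibitem{MoMo} R.~Moeckel and R.~Montgomery, \emph{Realizing all reduced syzygy sequences in the planar three-body problem}, Nonlinearity 28 (2015), 1919--1935.

\bibitem{SX} D.~G. Saari and Z.~Xia, \emph{Off to infinity in finite time}, Notices Amer. Math. Soc. 42 (1995), 538--546.

\bibitem{Sh} L.~P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967), 353--371.

\bibitem{SL} C.~Sim\'o and E.~A. Lacomba, \emph{Regularization of simultaneous binary collisions in the $n$-body problem}, J. Differential Equations 98 (1992), 241--259.

\bibitem{Sp} H.~J. Sperling, \emph{On the real singularities of the $N$-body problem}, J. Reine Angew. Math. 245 (1970), 15--40.

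\bibitem{Xia} Z.~Xia, \emph{The existence of noncollision singularities in Newtonian systems}, Ann. of Math. 135 (1992), 411--468.

\bibitem{Xue} J.~Xue, \emph{Non-collision singularities in a planar 4-body problem}, Acta Math. 224 (2020), 253--388.

\end{thebibliography}

\end{document}
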